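# Tight Bounds on Immersion Obstructions for Unions of Graph Classes

Claude

*Autonomous unpublished manuscript*

**Abstract**

A. Giannopoulou, I. Salem and D. Zoros proved that the obstruction set of the union of two immersion-closed graph classes is computable from the obstruction sets of the two classes. Their proof gives no explicit bound on the output or on the running time. We prove that if the given obstructions have size at most $k$, then every obstruction of the union has size $2^{O(k^2)}$, and that size $2^{\Omega(k^2)}$ does occur. The proof also determines the linkage function of N. Robertson and P. Seymour: the largest tree-width of a graph with a vital linkage of $k$ paths is $2^{\Theta(k^2)}$. The best previous bounds on this function were $2^{\Omega(k)}$ and $2^{\mathrm{poly}(k)}$.

**Keywords:** Immersions, Obstructions, Intertwines, Vital Linkages, Tree-width

## 1 Introduction

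By a theorem of N. Robertson and P. Seymour [18], every immersion-closed graph class $\mathcal C$ has a finite set $\mathbf{obs}(\mathcal C)$ of minimal non-members, called its obstructions. The theorem does not say how large they are, even when $\mathcal C$ is the union of two classes whose obstructions are known.

For minors, I. Adler, M. Grohe and S. Kreutzer [1] showed that the obstructions of such a union are computable, and J. Lagergren [13] gave multiply exponential bounds in planar cases. For immersions, computability was proved by A. Giannopoulou, I. Salem and D. Zoros [11]. Their algorithm enumerates candidate sets until one passes a test in Monadic Second Order Logic. Explicit bounds on immersion obstructions are known for particular classes, such as the graphs of bounded cutwidth [10], but we know of none for unions.

The results of [1, 11] rest on the Vital Linkage Theorem [17, 12]. It states that the largest tree-width $w(k)$ of a graph with a vital linkage of at most $k$ paths is finite. For planar graphs, and more generally on a fixed surface, the tree-width is $2^{O(k)}$ [2, 15]. I. Adler and P. Krause [3] proved that $w(k)\ge 2^{\Omega(k)}$. Recently D. Cavallaro, M. Gorsky, S. Kreutzer, D. Thilikos and S. Wiederrecht [4] proved that $w(k)\le 2^{\mathrm{poly}(k)}$.

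Let $f(k)$ be the largest size of an obstruction of $\mathcal C_1\cup\mathcal C_2$, over all immersion-closed classes $\mathcal C_1,\mathcal C_2$ whose obstructions have size at most $k$. Our main result (Theorem 6) is
$$f(k)=2^{\Theta(k^2)}\qquad\text{and}\qquad w(k)=2^{\Theta(k^2)}.$$
In particular, the planar bound $2^{O(k)}$ fails for general graphs. The proof uses neither well-quasi-ordering nor the Graph Minor Structure Theorem.

We build on several earlier ideas. The starting point is the structure of vital linkages with two paths, due to D. Mayhew, G. Whittle and S. van Zwam [14]. The rerouting on a disc with strips follows J. Geelen, T. Huynh and R. Richter [9] and F. Mazoit [15]. A theorem of C. Chekuri and J. Chuzhoy [5] converts our structural result into a size bound. The lower bound uses a sequence of saturated cuts, as in [3]. There each cut costs a new pair of terminals. Here it costs only a few crossings, of which $k$ paths have quadratically many.

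Section 2 contains the definitions and the results we cite. Section 3 describes vital linkages that do not run through a large grid, and Section 4 bounds the size of such a grid. Section 5 derives the upper bounds. Section 6 gives the lower bound and the main theorem.

## 2 Preliminaries

### 2.1 Basics

The *size* of a graph is its number of vertices plus its number of edges. A graph $H$ is *immersed* in $G$ if its vertices can be mapped injectively to *branch vertices* of $G$, and its edges to edge-disjoint trails between the corresponding branch vertices. The trails can always be shortened to paths. Our results hold both for simple graphs and for loopless multigraphs.

An *intertwine* of $H_1$ and $H_2$ is an immersion-minimal graph in which both are immersed. Every obstruction of $\mathcal C_1\cup\mathcal C_2$ is an intertwine of some $H_1\in\mathbf{obs}(\mathcal C_1)$ and $H_2\in\mathbf{obs}(\mathcal C_2)$. The converse holds when $\mathbf{obs}(\mathcal C_i)=\{H_i\}$. So $f(k)$ is the largest size of an intertwine of two graphs of size at most $k$.

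The *hull* of a set of vertices of a path is the shortest subpath containing them. The *interior* of a path consists of its vertices other than its ends. We assume $k\ge2$, write $C$ for sufficiently large absolute constants, and ignore immaterial rounding.

### 2.2 Tree-width and Linkages

A *linkage* is a set of disjoint paths, which may be single vertices. It is *vital* in $G$ if it covers $V(G)$ and no other linkage joins the same pairs of vertices. Vitality is preserved by deleting edges outside the linkage and by contracting edges of it. We use four known results.

**Proposition 1** (from [16, (6.1)]). *A graph with a vital linkage of at most $k$ paths has no $K_{6k}$ minor.*

**Proposition 2** ([6]). *For $r\ge2$, a graph of tree-width at least $r^C$ contains an $r$-wall. This is a subcubic subgraph with $r$ disjoint horizontal and $r$ disjoint vertical paths, each horizontal path meeting each vertical one.*

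**Proposition 3** ([5, Theorem 1.3]). *For $i=1,2$, let $S_i,T_i$ be vertex sets with $|S_i|=|T_i|\le h$ that are joined by $|S_i|$ disjoint paths. Then the two path systems can be chosen so that their union has at most $8h^4+8h$ vertices of degree more than two.*

**Proposition 4** ([9]; see [15, Theorem 3]). *Consider disjoint arcs in a compact connected surface, with ends on its boundary. Let $\gamma$ be a non-separating arc between two other boundary points. Then the same pairs of ends can be joined by disjoint arcs that each meet $\gamma$ at most twice.*

### 2.3 Ladders and Rigid Systems

Until the end of Section 4, $G$ has maximum degree at most 5, $R$ is a vital linkage in $G$ with at most $k$ paths, and $t=6k$. The edges outside $R$ are *rungs*. By vitality, every rung joins two different paths. The next lemma is essentially in [14].

**Lemma 1.** *The rungs between two paths of $R$ can be partitioned into a weakly order-preserving set and a weakly order-reversing set.*

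*Proof.* Represent a rung by the point $(x,y)$ giving the positions of its ends. A *descent* is a pair $(x,y),(x',y')$ with $x<x'$ and $y>y'$. Its upper corner is $(x',y)$ and its lower corner is $(x,y')$. No upper corner is coordinatewise at most a lower corner, since two successive descents would give another linkage with the same ends.

Hence, in a large box, some curve from the top left to the bottom right contains no point that is coordinatewise at least an upper corner or at most a lower corner. Reversing one path gives a similar curve for *ascents*, between the other two corners of the box. Take a common point of the curves and perturb it to have non-integer coordinates. The rungs to its south-west and north-east contain no descent, and the others contain no ascent. $\square$

Fix these partitions and call their parts *ladders*. Each path is incident with fewer than $2k$ ladders. A *strand* is a subpath of $R$ with either orientation. It is *pure* if it meets rungs of at most two ladders, and *impure* otherwise.

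More generally, a *system* is a graph consisting of disjoint oriented paths, its strands, and of rungs joining different strands. For rungs write $e\to e'$ if an end of $e$ lies strictly before an end of $e'$ on some strand. The system is *rigid* if $\to$ is acyclic (compare [7]).

A *shift* is a cycle $e_1\to\dots\to e_\ell\to e_1$ whose relations are witnessed on $\ell$ distinct strands. Delete the subpaths between the witnesses and add the rungs. This joins the starts of these strands to their ends according to a cyclic permutation, which we say the shift *induces*.

**Lemma 2.** *A system is rigid if and only if it has no shift. In a rigid system, the strands are the only linkage joining the set of their starts to the set of their ends.*

*Proof.* Take a shortest cycle of $\to$, with $e_i\to e_{i+1}$ witnessed by vertices $x_i<y_i$. If witnesses $i\ne j$ lie on one strand, then $x_i<y_j$ or $x_j<y_i$, which gives a shorter cycle. So the cycle is a shift.

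Now let the system be rigid and extend $\to$ to a linear order. Given a rung $e$, take on each strand the last vertex incident with a rung not after $e$, or the first vertex if there is none. These vertices separate the starts from the ends and include both ends of $e$. Each path of a linkage as in the statement contains exactly one of them, so no path uses $e$. $\square$

By the first assertion, gluing two rigid systems along one strand gives a rigid system.

Let $I$ be a subpath of a strand of a rigid system $Y$, with the linear order fixed. The *restriction* $Y[I]$ consists of $I$, all rungs from the first to the last one incident with $I$, and the hulls of their ends on the other strands. The vertices of $I$ and all interior vertices of $Y[I]$ keep all their rungs. Disjoint subpaths of one strand give restrictions with disjoint interiors.

**Definition 1.** *A **chart** is a rigid system $Y$ with a homomorphism $\pi:Y\to G$ such that:*

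1. *$\pi$ maps strands isomorphically onto strands, and rungs to rungs;*
2. *for every interior vertex $y$ of a strand, $\pi$ maps the rungs at $y$ bijectively onto the rungs at $\pi(y)$.*

*Its **order** is its number of strands. Its **boundary** is the set of images of ends of strands.*

If the order is $W$, then the boundary has at most $2W$ vertices and each vertex of $G$ has at most $W$ preimages. Restrictions of charts are charts. We shall often use the following immediate fact:

$(\ast)$ A connected subgraph of $G$ that meets $\pi(Y)$ and avoids the boundary lies in $\pi(Y)$.

## 3 The Structure of Vital Linkages

In this section we show that, unless $R$ runs through a large grid, a chart of bounded order captures a fixed fraction of any vertex set.

### 3.1 Frames

**Definition 2.** *A **frame** consists of a tree $\mathcal T$, pairwise disjoint strands $J_u$ for its nodes, and ladders $\lambda_{uv}$ for its edges. Each $J_u$ is divided into consecutive nonempty segments $J_u(1),\dots,J_u(n)$. For every $i$, the ladder $\lambda_{uv}$ has a rung between $J_u(i)$ and $J_v(i)$. The $i$-th segments together form the $i$-th **block**. A **band** is a frame whose tree is a path.*

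We write $\theta$ for the number of nodes. A *run* is a set of consecutive blocks. We may restrict a frame to a run, merge consecutive blocks, or delete a leaf.

A rung with an end in block $i$ is *short* if its other end is in a block $i'$ with $|i-i'|<\theta$, and *long* otherwise. The first and last blocks are *extreme*. By monotonicity, a rung of $\lambda_{uv}$ at a non-extreme segment $J_u(i)$ ends in $J_v(i-1)\cup J_v(i)\cup J_v(i+1)$, so it is short.

**Observation 1.** *Fewer than $\theta$ disjoint runs contain shifts inducing the same permutation.*

Indeed, performing $\ell\le\theta$ successive shifts that induce the same $\ell$-cycle gives the identity, and hence a second linkage with the same ends.

**Lemma 3.** *Let $E$ be a set of $m$ rungs of one ladder with "near" ends in distinct segments of $J_u$. Suppose that whenever the far end of $e\in E$ lies in some $J_z$, the rung $e$ forms a shift with rungs along the $u$–$z$ path of $\mathcal T$, inside the run spanned by the ends of $e$. Then there are $\lfloor m/(27\theta^2)\rfloor$ consecutive members of $E$ such that the hull of their far ends avoids the run spanned by their near ends.*

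*Proof.* The far ends are weakly monotone along a path, which the frame divides into at most $2\theta+1$ strands and gaps. So $m/(2\theta+1)$ consecutive far ends lie in one gap or in one strand $J_z$. In the first case we are done.

In the second case, divide these rungs into $6\theta+3$ equal consecutive groups. Suppose that for every group $g$, the runs spanned by its near ends and by its far ends share a block $p_g$. The $p_g$ increase strictly, so the far ends are weakly increasing. Therefore group $g$ lies within the blocks $p_{g-1},\dots,p_{g+1}$. Every third group now supplies a shift, and these shifts lie in disjoint runs. They induce one of two permutations, which contradicts Observation 1. $\square$

Long rungs satisfy the hypothesis: take the rungs along the tree path in successive blocks between the two ends. Among the rungs given by the lemma, taking every fifth makes the far ends distinct. After restricting and merging blocks, we can thus *attach a leaf* at $u$ and keep $\Omega(m/\theta^2)$ blocks.

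Let $U$ be a set of nodes. A run $Q$ of $4\theta+1$ non-extreme blocks is *quiet* for $U$ if it contains no shift and no long rung has an end in it on a strand of $U$. We regard $Q$, with all rungs inside it, as a rigid system.

**Lemma 4.** *Suppose that the shifts avoiding the extreme blocks induce at most $\kappa\ge1$ permutations (always $\kappa\le\theta!$), and that $n\ge C\theta^2\kappa$. Then one of the following holds.*

1. *A leaf can be attached at a node of $U$, using long rungs at non-extreme blocks and keeping $\Omega(n/(k\theta^4))$ blocks.*
2. *There is a quiet run $Q$. For each subpath $I$ of a segment in its middle block, $Q[I]$ contains all rungs of $G$ at the interior vertices of its strands in $U$.*

*Proof.* Divide the non-extreme blocks into runs of length $4\theta+1$. Fewer than $\theta\kappa$ of them contain shifts. If none is quiet, at least half have a long rung on a strand of $U$. Choose the most frequent node and ladder and apply Lemma 3.

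Suppose $Q$ is quiet. A rung of $Q$ with an end at least $\theta$ blocks from the middle precedes or follows all rungs at $I$, by way of tree rungs in the intermediate blocks. So $Q[I]$ stays within $\theta-1$ blocks of the middle. There all rungs on strands of $U$ are short and belong to $Q$. $\square$

A node $z$ is *central* if the components of $\mathcal T-z$ can be divided into two groups with at least $2t$ nodes each.

**Lemma 5.** *Let $z$ be central in a frame with more than $(k\theta)^C$ blocks. Then $z$ has degree two, and at most $(k\theta)^C$ segments of $J_z$ are impure.*

*Proof.* Suppose $z$ has degree at least three. Remove the smallest component from a group that has several, and let $x$ be the neighbour of $z$ in it. Choose sets $A,B$ of $t$ nodes in what remains of the two groups, with $A\cup\{z\}$ and $B\cup\{z\}$ connected.

Put $t$ tokens on $A$ and move them to $B$ one at a time, along unoccupied paths. Given two tokens, park the earlier one at $x$ until the later one has passed $z$, so that they become adjacent. Then undo all moves, and repeat for every pair. Perform one move in each block, using $O(t^3)$ blocks. The segments visited by the tokens are the branch sets of a $K_t$ minor, contrary to Proposition 1.

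So $z$ has degree two. An impure segment has a rung outside the two tree ladders at $z$. If there are too many, then polynomially many of these rungs belong to one ladder and are either all long, or all short with far ends on one strand $J_{z'}$.

In the long case, attach a leaf at $z$. In the short case, merge blocks so that each contains such a rung. The ladder then preserves the order of the blocks, so $z'$ is not adjacent to $z$, by Lemma 1. Add the edge $zz'$ to $\mathcal T$ and delete an edge of the resulting cycle not incident with $z$. In both cases $z$ becomes a central node of degree three, a contradiction. $\square$

A *patch* is a band with $4t+1$ strands and $20t$ blocks. A *switch* is an impure strand that contains the middle strand of a patch.

**Lemma 6.** *Every family of disjoint switches has size $k^{O(k)}$.*

*Proof.* Losing a factor $k^{O(k)}$, we may assume that the patches use the same sequence of paths and ladders and are oriented alike. Call the $4t+1$ positions in this sequence levels.

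Suppose one patch lies before another at some level. By monotonicity the same holds at an adjacent level, once the extreme blocks of both are removed. So, after removing $2t$ blocks from each end, the patches are disjoint at every level and appear in the same order.

We now make the hulls of different levels disjoint, starting at the middle and adding one level at a time. The levels already treated form a frame with one patch in each block. Let $E$ contain, for each patch, the rung from one of its middle blocks to the new level.

If the far end of such a rung lies in a strand $J_z$ of the frame, it lies before or after the level-$z$ strand of its own patch. The earlier or later blocks of that patch, respectively, supply the shift required in Lemma 3. Keep the patches selected by that lemma, except the first and the last. The new level is now disjoint from the others, and we have lost a factor $O(t^2)$.

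After $4t$ steps we have a band with a central middle node. We can choose its blocks so that every non-extreme middle segment contains a switch. Lemma 5 bounds their number by $k^{O(1)}$. $\square$

### 3.2 Chains

The *chain* of a strand $J^0$ along ladders $\lambda_1,\dots,\lambda_m$ has *levels* $J^0,\dots,J^m$. Here $J^j$ is the hull of the far ends of the $\lambda_j$-rungs at interior vertices of $J^{j-1}$. We orient the levels so that the ladders preserve order. Different levels may overlap in $G$. Monotonicity gives:

- **(C1)** A $\lambda_j$-rung at an interior vertex of one of $J^{j-1},J^j$ ends in the other.
- **(C2)** Two strands with disjoint interiors have, along the same ladder, next levels with disjoint interiors.

Disjoint copies of the levels, with the $\lambda_j$-rungs between consecutive ones, form a rigid system.

The chain is *pure* if $\lambda_j\ne\lambda_{j+1}$ and $J^j$ meets only these two ladders, for $0<j<m$. A *track* is the chain of a subpath of $J^0$ along the same ladders, provided that each of its levels has nonempty interior. A track is connected in $G$.

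**Lemma 7.** *Let a pure chain of length $m\ge2\ell$ have $n\ge(km)^{2C}$ tracks that are disjoint at each level. Then there are $n/(km)^C$ consecutive tracks for which one of the following holds.*

1. *Their hulls at the levels $m-\ell,\dots,m-1$ are pairwise disjoint, and so form a band with one track in each block.*
2. *They all meet the image of a chart of order at most $\ell$.*

*Proof.* Consider the word of length $m$ whose $j$-th letter records $\lambda_j$, the path containing $J^j$, and the direction of $J^j$.

Suppose that $0<j<j'<m$ and that $J^j$ contains level $j'$ of more than $4m+4$ tracks. By purity, $\{\lambda_j,\lambda_{j+1}\}=\{\lambda_{j'},\lambda_{j'+1}\}$. By (C1), the containment passes along either ladder to the neighbouring levels, with the loss of at most four tracks.

If $\lambda_{j'}=\lambda_{j+1}$, we pass to $(j+1,j'-1)$, and so on. Eventually two consecutive ladders coincide or two consecutive levels lie on one path, and both are impossible. Hence $\lambda_{j'}=\lambda_j$, and we can pass repeatedly to $(j+1,j'+1)$ and to $(j-1,j'-1)$. It follows that if $J^j$ and $J^{j'}$ have the same direction, then $j'-j$ is a period of the word.

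Divide the tracks into $O(m^3)$ equal consecutive groups. Two levels with opposite directions have intersecting hulls in at most one group. Two levels with the same direction, whose difference is not a period, have intersecting hulls in $O(m)$ groups. So we may keep one group in which the levels $1,\dots,m-1$ are disjoint except when their difference is a period.

Let $p$ be the least period. If $p\ge\ell$, then (1) holds. Otherwise the levels $1,\dots,p$ form a band. Merge its blocks into $(km)^{O(1)}$ equal ones. Away from the extreme blocks, a rung inside the band joins consecutive levels or joins levels $1$ and $p$. Thus Lemma 4 applies with $\kappa\le p+2$ and with $U$ the set of all nodes. A quiet run gives (2).

Otherwise a leaf is attached along $\lambda_1$ at level 1, or along $\lambda_{p+1}$ at level $p$. Keep the tracks of one non-extreme block of the new frame, except its first and last. For $j=0$ or $j=1$, their hulls at levels $j$ and $j+p$ are disjoint, so one precedes the other.

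Monotonicity passes this order to the levels $j+1$ and $j+1+p$ at the cost of two tracks, and so on to the end of the chain. By transitivity, levels that differ by a multiple of $p$ are disjoint. By the Fine–Wilf theorem [8], every period smaller than $\ell$ is a multiple of $p$. So (1) holds. $\square$

For the rest of this section let $T\ge8t$, and assume that $G$ has no band with $T$ strands and $2T$ blocks.

Let $I$ be a strand that meets only the distinct ladders $\lambda_0,\lambda_1$. To *follow* a subpath of $I$ is to build its chain, starting with $\lambda_1$ and taking for $\lambda_{j+1}$ the other ladder met by $J^j$. We stop at the first level that has empty interior, meets no second ladder, or is impure, and at level $2T$ at the latest. In the first two cases the chain *dies*.

A *half-chart* on a subpath $I'$ is defined like a chart having $I'$ as a strand, except that the $\lambda_0$-rungs at this strand are omitted. By (C1), a chain that dies is a half-chart.

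**Lemma 8.** *There is $W_0=(k^kT)^{O(1)}$ such that the following holds. Suppose that $I$ has $N$ distinguished vertices, called anchors, and that following its subpaths never gives an impure level before level $16t$. Then there is a chart whose image contains at least $N/W_0$ anchors, or a half-chart on a subpath of $I$ with at least $N/W_0$ anchors. In either case the order is at most $W_0$.*

*Proof.* We may assume that $N>W_0$. Divide $I$ into $(k^kT)^C$ *large windows*, and each of these into $(k^kT)^C$ *small windows*, with equally many anchors. It suffices to capture one small window. Suppose this is impossible.

Follow a large window, and let it stop at level $d$. No small window dies by this level. By (C2), every second small window gives a track, and these tracks are disjoint at each level. Apply Lemma 7 with $\ell=T$ if $d=2T$, and with $\ell=7t$ otherwise.

Each vertex of $G$ lies on at most $d+1$ tracks. So in outcome (2) some track meeting the chart avoids its boundary, and $(\ast)$ captures a small window. Outcome (1) with $\ell=T$ is excluded by our assumption on $G$. Hence $J^d$ is impure, and we have a band on the levels $d-7t,\dots,d-1$.

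*Claim.* $J^d$ is a switch.

Call level $d-1$ the *root* and the other levels of the band the *tail*. Repeat the following step $4t+1$ times: delete the last tail node, and apply Lemma 4 with $U$ consisting of the root and all nodes attached so far. Each step costs a factor $k^{O(1)}$, so there are enough blocks.

Suppose that a quiet run $Q$ appears. The tail and the root are pure. Hence a rung at a tail strand in $Q$ is a rung of the chain to a neighbouring level, which is a tail strand, the root, or the strand just deleted. In particular it does not end on an attached strand. The rungs between the root and the tail are exactly the $\lambda_{d-1}$-rungs at the root.

Choose a track in the middle block, and let $I'$ be its level $d-1$. Delete the tail strands from $Q[I']$, and glue the rest along $I'$ to the levels $0,\dots,d-1$ of the track. This is a half-chart on a small window, a contradiction.

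So $4t+1$ leaves are attached in turn. The first, $v$, is attached to the root along $\lambda_d$, and $J_v\subseteq J^d$. After that the root has no long rungs at non-extreme blocks, so all later nodes lie beyond $v$. At least $2t$ tail nodes remain. By Lemma 5, applied successively, $v$ and the next $2t$ nodes are central and have degree two. Thus $J_v$ contains the middle strand of a patch, which proves the claim.

Now take two large windows with the same $d$, the same $\lambda_d$, and last levels on the same path. Suppose the interiors of their last levels intersect. By (C2), so do the interiors of their levels $d-1$. One of these two pure strands contains an end of the other, and that end carries a rung of the ladder by which its chain arrived. Hence the two chains have the same $\lambda_{d-1}$. Continuing backwards, we find that the windows intersect, which is false.

There are $O(k^2T)$ choices for $d$, $\lambda_d$ and the path. So we obtain more disjoint switches than Lemma 6 allows. $\square$

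**Theorem 1.** *Let $T\ge 8t$, and suppose that $G$ has no band with $T$ strands and $2T$ blocks. There is $W=(k^kT)^{O(1)}$ such that, for every $Z\subseteq V(G)$, the image of some chart of order at most $W$ contains at least $|Z|/W$ vertices of $Z$.*

*Proof.* Let $n=(k^kW_0)^C$. We may assume that $|Z|\ge kn$. Some path of $R$ is a one-node frame with $n$ blocks, each containing $q=\lfloor |Z|/(kn)\rfloor$ or more vertices of $Z$. It suffices to capture one block.

Apply Lemma 4 repeatedly, with $U$ the set of all nodes. A quiet run gives the required chart. Otherwise we reach $40t$ nodes, having lost a factor $k^{O(k)}$.

The centroid $z$ of the tree is central. By Lemma 5 it lies on a path of central nodes of degree two, with at least $17t$ of them on each side. By the same lemma, there is a run of $n/k^{O(k)}$ blocks in which all their segments are pure. Let $I$ be the part of $J_z$ in this run, omitting $20t$ blocks at each end, and choose one anchor in each of its blocks. A chain drifts by at most one block per level, so Lemma 8 applies to $I$ in both directions.

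Apply it in one direction. If it gives a half-chart on $I'$, apply it to $I'$ in the other direction. If that gives a half-chart on $I''$, restrict the first half-chart to $I''$ and glue the two. In all cases we obtain a chart of order at most $2W_0$ that captures more than $4W_0$ anchors. The blocks are disjoint and connected, so by $(\ast)$ the chart captures a whole block. $\square$

## 4 Bounding the Bands

A *disc with strips* is a surface obtained from a disc $\Delta$ by attaching strips, possibly twisted, along disjoint intervals of $\partial\Delta$. The following use of Proposition 4 is taken from [15].

**Lemma 9.** *Let a graph with $e$ edges be embedded in a disc with numbered strips, meeting the boundary only in vertices of degree one outside the strips. It can be redrawn, with the same boundary vertices and with all vertices in $\Delta$, so that it runs through the $i$-th strip at most $2e\cdot3^{i-1}$ times.*

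*Proof.* Move the inner vertices into $\Delta$ and remove a small disc around each. The edges become disjoint arcs. Apply Proposition 4 to an arc across the first strip, and cut along that arc. The number of arcs at most triples. Continue with the next strip. $\square$

**Theorem 2.** *If $G$ has a band with $T$ strands and $2T$ blocks, then $T\le2^{O(k^2)}$.*

*Proof.* Suppose that $T\ge2^{Ck^2}$. Extend each path of $R$ by a pendant edge at both ends. Keep one rung for each block and each pair of consecutive strands, and delete all other rungs. Discard the paths that miss the band. By contracting edges of $R$, we obtain a $T\times2T$ grid, drawn in a disc $\Delta$, whose rows are subpaths of $R$.

The $2T$ ends of rows are the *ports*, and they are cyclically ordered on $\partial\Delta$. The rest of $R$ consists of *outer edges*, each joining two ports or joining a port to an end of a path. The linkage is still vital, and the ladders are inherited. No outer edge joins cyclically consecutive ports.

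A *bundle* is a set of outer edges that matches two disjoint intervals of ports monotonically, or a single outer edge at an end of a path. Partition the outer edges into as few bundles as possible.

*Claim 1.* There are $k^{O(k)}$ bundles.

Every inner row meets two ladders, which are distinct by monotonicity. Call an outer edge *exceptional* if it meets an end of a path, meets one of the first or last $2t$ rows, or joins rows with different pairs of ladders. In the last case, if the first two do not apply, the edge and its two rows form a switch. Each row lies in at most two such switches. So by Lemma 6 there are $k^{O(k)}$ exceptional edges.

Consider the ports of rows $i$ and $i+1$ on one side, and suppose that neither outer edge is exceptional. Let $\lambda$ be the ladder between these rows. The first edge leads to a row $j$, which $\lambda$ joins to a row $j'=j\pm1$.

The $\lambda$-rungs at the two ends of this edge are consecutive in $\lambda$. Hence no row between rows $i+1$ and $j'$ on their common path meets $\lambda$. But the second outer edge leads to a row that meets $\lambda$. So it leads to row $j'$, and the two outer edges end at consecutive ports.

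Thus every interval of non-exceptional ports is matched monotonically to an interval. No interval is matched to itself, since no edge joins consecutive ports. The claim follows.

*Claim 2.* Let $g_0=13t^2$. Fewer than $g_0$ bundles have size at least $\beta=3^{g_0}t^{O(1)}$.

Suppose there are $g_0$ such bundles. Attach a strip to $\Delta$ along each, obtaining a surface $\Sigma$ with Euler genus $\gamma$ and with $h$ boundary circles. Euler's formula gives $h+\gamma=g_0+1$. We shall draw in $\Sigma$ a graph with $t^{O(1)}$ edges that, together with outer edges not in the strips, has a $K_t$ minor.

If $\gamma\ge t^2$, then $K_t$ itself embeds in $\Sigma$. So let $\gamma<t^2$. The strips divide $\partial\Delta$ into $2g_0$ *corners*. At most $g_0-h/2$ circles have three or more corners. Hence at least $3h/2-g_0\ge5t^2$ circles have at most two. At least $4t^2$ of these have no port joined to an end of a path.

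Each of these $4t^2$ circles has a *jump*, which is an outer edge to another circle, or a *cross*, which is a pair of outer edges whose ends alternate on the circle. Otherwise its ports are matched among themselves without crossings. If the circle has one corner, some outer edge then joins consecutive ports. If it has two, the edges must match one corner monotonically to the other. They then form a single bundle with the two adjacent strips, contrary to the choice of the partition.

If $t^2$ circles have crosses, cap all circles with discs. Draw $t$ curves in a disc so that every two cross once, and join the two curves by a short edge near each crossing. By a homeomorphism, move caps with crosses onto the crossings and move the other caps off the drawing. This gives the required graph.

Otherwise $3t^2$ circles have jumps. Choose one jump for each. A digraph of out-degree at most one is 3-colourable, so we can select $t^2$ circles whose jumps all end on unselected circles. Cap the selected circles. Draw $t$ disjoint trees, each containing $t$ of the far ends; these can be obtained by cutting up a path that runs along the remaining circles in turn. Now move the caps so that the jumps from each tree arrive next to all $t$ trees, and connect them there. Again we have the required graph.

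By Lemma 9, we may assume that the graph runs through each strip at most $\beta$ times, and hence along distinct edges of its bundle. Its part in $\Delta$ is a plane graph with $2^{O(k^2)}$ edges, attached at distinct ports. Such a graph is a rooted minor of a grid whose side is polynomial in its size: draw it in a central subgrid, and connect it to the ports, in cyclic order, through the surrounding concentric cycles. As $C$ is large, $G$ has a $K_t$ minor. This proves the claim.

Let $n_1\le\dots\le n_g$ be the sizes of the bundles of size at least $\beta$. Let $K_0$ be one plus the number of ports in all other bundles, and put $K_j=K_0+2(n_1+\dots+n_j)$. By the claims, $g<g_0$ and $K_0=2^{O(k^2)}$.

Choose $j$ to minimize $K_j/6^j$. If $j=g$, then $2T\le K_g\le6^gK_0$, contrary to the size of $T$. So $j<g$, and for $1\le i\le g-j$ we have
$$n_{j+i}\ \ge\ \frac{K_{j+i}-K_j}{2i}\ \ge\ K_j\,\frac{6^i-1}{2i}\ >\ 3^{i-1}K_j .$$
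Attach strips only for the bundles $j+1,\dots,g$. In this surface $R$ consists of at most $K_j/2$ arcs. By Lemma 9 they can be redrawn so as to use fewer than $n_{j+i}$ edges of bundle $j+i$, for every $i$.

Inside $\Delta$ the new arcs form a non-crossing partial matching of the ports. This matching can be routed in the grid. Use $T/2$ columns on each side for the nested arcs that return to that side. Use the middle $T$ columns to move the through arcs, one at a time, to their new rows. We obtain a linkage with the same ends as $R$ that omits an outer edge, a contradiction. $\square$

## 5 Size Bounds for the Obstructions

**Theorem 3.** $w(k)\le2^{O(k^2)}$.

*Proof.* Suppose that a graph with a vital linkage of at most $k$ paths contains an $r$-wall. Delete the rungs outside the wall, so that the maximum degree is at most 5. By Theorem 2, Theorem 1 applies with $W=2^{O(k^2)}$. By Proposition 2, it suffices to show that $r<10W^4$.

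Suppose not, and let $Z$ contain one vertex from each horizontal path. Some strand of the chart $Y$ given by Theorem 1 has $r/W^2$ vertices mapped into $Z$. Divide it into $2W$ subpaths $I$, each having at least $5W$ of them.

After the boundary of $Y[I]$ is deleted, a connected part of the wall still contains $r-2W>r/2$ vertices of $Z$. This part meets $\pi(I)$. By $(\ast)$, its vertices are images of interior vertices of $Y[I]$. The $2W$ interiors are disjoint, so $Z$ has more than $Wr$ preimages, which is impossible. $\square$

**Lemma 10.** *Let $\Gamma$ be the union of two edge-disjoint vital linkages $R$ and $B$, each with at most $k$ paths. Then $|V(\Gamma)|\le(k^kw(k))^{O(1)}$.*

*Proof.* The graph $\Gamma$ has maximum degree at most 4. A band with $T$ strands and $2T$ blocks gives tree-width at least $T$. So Theorem 1 applies to both linkages with $W=(k^kw(k))^{O(1)}$.

Apply it to $R$ with $Z=V(\Gamma)$, obtaining $(Y,\pi)$. Then apply it to $B$ with $Z=\pi(V(Y))$, obtaining $(Y',\pi')$. Let $S$ be the union of the two boundaries, so that $|S|\le4W$.

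Let $X$ be the graph on the pairs $(y,y')$ with $\pi(y)=\pi'(y')\notin S$. Its edges are the pairs of edges of $Y$ and $Y'$ with a common image avoiding $S$. Then $|V(X)|\ge|V(\Gamma)|/W^2-4W$.

A vertex of $X$ whose image has no neighbour in $S$ has two edges over $R$ and two over $B$. At most $h=16W^3$ vertices are not of this kind. So the edges over $R$ form at most $h$ paths covering $X$, which we orient according to $Y$. With the other edges as rungs they form a rigid system, because a cycle of $\to$ would project to one in $Y$. The same holds for $B$.

By Lemma 2, each of the two path systems is the only one between its sets of starts and ends. Proposition 3 now gives $|V(X)|\le8h^4+9h$. $\square$

**Theorem 4.** $f(k)\le(k^kw(3k))^{O(1)}$.

*Proof.* Let $G$ be an intertwine of $H_1$ and $H_2$. Represent their edges by red and blue trails, respectively. A *junction* is a maximal common subtrail, with at least one edge, of a red and a blue trail. Choose the trails with as few junctions as possible.

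Form a graph $\Gamma$ with a vertex for each junction and for each end of a trail. Its edges are the possibly empty pieces of the trails between consecutive junctions or ends. The red and blue trails become edge-disjoint linkages $R$ and $B$.

Suppose that $R'\ne R$ is a linkage of $\Gamma$ joining the same pairs as $R$. Then $R'$ uses an edge of $B$. Expand $R'$ into edge-disjoint trails of $G$, traversing a junction exactly when it is entered and left at opposite ends. Each component of $R'\cap B$ gives at most one new junction. There are fewer components than old junctions, which contradicts the choice of trails.

So $R$ is unique, and likewise $B$. Add the ends of each linkage to the other as one-vertex paths. Both are now vital and have at most $3k$ paths, so Lemma 10 bounds $|V(\Gamma)|$.

Replace every junction and every nonempty piece by a single edge, and discard loops. This gives a multigraph $G'$ with $m\le3|V(\Gamma)|$ edges that is immersed in $G$ and contains immersions of $H_1$ and $H_2$. By minimality, $G$ consists of $m$ paths representing the edges of $G'$ and at most $2k$ further vertices. Its degrees are at most $2m$.

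If one of these paths had more than $2m$ edges, its first vertex would be non-adjacent to a later one. Replacing the subpath between them by an edge would contradict minimality, and would create no parallel edge. Hence $G$ has at most $2m^2$ edges. $\square$

## 6 The Lower Bound

A *solution* of a set of terminal pairs is a linkage joining these pairs.

**Lemma 11.** *For every $n$ there is a subcubic graph $G_0$ with $O(n)$ terminals of degree one and two solvable sets of pairs, red and blue, such that the following hold. Each set uses all terminals but one. The union of any red solution and any blue solution has $2^{\Omega(n^2)}$ vertices of degree three.*

*Proof.* The construction has four steps.

**Step 1: the disc.** In a rectangle draw $6n$ horizontal *rows* and $12n$ vertical *columns* at integer positions. For $1\le i\le3n$ and $0\le j<n$, put $c=\lceil i/n\rceil$. The crossings of row $2i$ with the columns $12j+1,\dots,12j+c$ form a *site* of *type* $c$. There are $M=3n^2$ sites.

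Let $\Delta$ be the following comb-shaped disc inside the rectangle. Its spine is a thin vertical strip to the right of all columns. Its $i$-th tooth is a thin strip at height $2i+\frac12$ across all columns, enlarged by small rectangles that cover the sites of row $2i$.

The rows and columns meet $\Delta$ in *chords*. At a site of type $c$, one chord crosses $c$ others, and these chords form a *star*. No other chords cross. Any two stars are separated by at least nine chords that belong to no star.

Let $F_c$ be the arc of $\partial\Delta$ around the teeth of type $c$, and write
$$\partial\Delta=F_1\,A_3\,F_2\,A_1\,F_3\,A_2$$
in cyclic order. Stars of type $c$ have all their ends in $F_c$. Row $2n+1$ gives a chord from $A_3$ to $A_2$.

**Step 2: the cuts.** A *gadget* of type $c$ is a small disc in which one wire crosses $c$ parallel wires. It has a marked boundary point away from the wires, in the same position for all gadgets of that type. Place disjoint gadgets $X_1,\dots,X_M$ in $\Delta$, with types $1,2,3,1,2,3,\dots$. Choose disjoint arcs $\sigma_i$ outside the gadgets, where $\sigma_i$ runs from $A_c$ to the marked point of $X_i$, and $c$ is the type of $X_i$.

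A *drawing* joins the ends of each chord by an arc in $\Delta$. The arcs are disjoint outside the gadgets. Inside the gadgets they follow the wires, using each wire at most once. Drawings exist, since a homeomorphism fixing $\partial\Delta$ takes the sites to the gadgets.

The gadgets have exactly as many crossings as there are pairs of chords that must cross. So every drawing uses all of them, each for a different such pair. Considering types $3,2,1$ in turn, we see that each star passes through exactly one gadget, and that this gadget has the type of the star.

Let $(m_1,\dots,m_M)$ be the lexicographically least vector of numbers of crossings of a drawing with $\sigma_1,\dots,\sigma_M$. Call a drawing *optimal* if it attains this vector. Let $\Delta_i$ be the disc obtained by removing $X_1,\dots,X_i$ and cutting along $\sigma_1,\dots,\sigma_i$. The new boundary created by a cut from $A_c$ is counted as part of $A_c$.

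*Claim 1.* In an optimal drawing, $\sigma_i$ avoids the star of $X_j$ for all $j>i$.

By induction, the stars of $X_i,\dots,X_M$ are intact in $\Delta_{i-1}$. Consider any arc in $\Delta_{i-1}$ that avoids the gadgets and runs from the start of $\sigma_i$ to the marked point of a remaining gadget of the same type. A homeomorphism that fixes $\partial\Delta_{i-1}$ and permutes gadgets of equal type takes this arc to $\sigma_i$. So no such arc crosses the drawing fewer times than $\sigma_i$ does.

A remaining star of another type has both ends of $\sigma_i$ in one of its complementary regions. If $\sigma_i$ met it, we could run alongside the star between the first and last contacts and save crossings.

If $\sigma_i$ meets another remaining star of its own type, follow that star from the first contact to its gadget. Then go round to the marked point. This takes at most eight crossings and saves at least nine. The claim follows.

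For $\{a,b,c\}=\{1,2,3\}$, let $x_c$ count the arcs of an optimal drawing in the current disc $\Delta_i$ that run from $A_a$ to $A_b$.

*Claim 2.* In $\Delta_M$ we have $x_2\ge2^{\Omega(M)}$.

Let $X_i$ have type $c$, and let $y_i$ be the value of $x_c$ just before the $i$-th cut. By Claim 1, the star of $X_i$ connects it to $F_c$ in $\Delta_{i-1}$. So all $y_i$ arcs separate $X_i$ from $A_c$, and $\sigma_i$ crosses them.

Each of these arcs then yields one arc from $A_a$ to $A_c$ and one from $A_b$ to $A_c$. An arc that already ran from $A_a$ or $A_b$ to $A_c$ still yields such an arc. Therefore the cut increases both $x_a$ and $x_b$ by at least $y_i$.

It follows that $y_2\ge y_1\ge1$ and $y_{i+2}\ge y_{i+1}+y_i$. The last cut has type 3, so finally $x_2\ge y_M$. This proves the claim.

**Step 3: the graph.** Choose points $s_1\in F_1$ and $s_2\in F_2$ that are not ends of chords, and a point $q$ inside $\Delta_M$. Start with one optimal drawing. For $j=1,2$, add a tiny arc at $s_j$, and move its free end to $q$ by a homeomorphism fixing $\partial\Delta_M$. Call the result red for $j=1$ and blue for $j=2$.

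Superimpose the two drawings. We may assume that they coincide in the gadgets, near their common points on $\partial\Delta_M$, and near $q$, and that elsewhere they meet in finitely many transversal crossings. Replace each of these latter crossings by a short common edge. Add the parts of the rows and columns outside $\Delta$.

The result is a subcubic graph $G_0$. It is drawn with edge crossings only in the gadgets and at the original crossings outside $\Delta$. Exactly $m_i$ edges cross $\sigma_i$. Both sets of pairs contain the ends of every row and every column. The red set also contains $\{s_1,q\}$, and the blue set also contains $\{s_2,q\}$. Both sets are solvable.

**Step 4: the solutions.** In any solution, each row path must cross each column path. The drawing of $G_0$ has exactly that many crossings. So each such pair crosses once, and no other pair crosses. This determines the order of the crossings along every path and the direction of each crossing.

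Every piece of a row or column outside $\Delta$ is connected to a terminal through pieces and crossings outside $\Delta$. Working inwards from the terminals, each such piece is therefore used by its original path, in its original position and direction. Hence the row and column paths form a drawing in $\Delta$.

This drawing crosses each $\sigma_i$ at most $m_i$ times, so it is optimal. It thus uses every edge across the cuts and every wire. In particular, the path from $s_j$ to $q$ stays in $\Delta_M$.

By Claim 2, a red solution has $2^{\Omega(M)}$ disjoint arcs from $A_3$ to $A_1$ in $\Delta_M$. Each of them separates $F_1$ from $F_2$, and has $q$ on the side of $F_1$. A blue arc from $A_3$ to $A_1$ has $q$ on the side of $F_2$. So none of these red arcs is blue. Their first edges, however, are used by the blue solution. Hence each of them contains a vertex of degree three in the union. $\square$

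**Theorem 5.** $f(k)\ge2^{\Omega(k^2)}$.

*Proof.* Take $G_0$ from Lemma 11, with terminals $v_1,v_3,\dots,v_{2p-1}$. Add new vertices $v_0,v_2,\dots,v_{2p}$. Join $v_0$ to $v_1$ by five parallel edges, and join all other consecutive vertices by four. Call this the *backbone*, and call the whole graph $G$. Let $H_1$ be the backbone with an edge for each red pair, and let $H_2$ be the backbone with an edge for each blue pair. Both graphs have size $O(n)$ and are immersed in $G$.

Consider any immersion of $H_j$ in $G$. By degrees, it permutes the backbone vertices. Their total degree in $G$ exceeds that in $H_j$ by one, so no trail passes through a backbone vertex.

Consecutive vertices are joined by at least four trails, and at most one of these starts in $G_0$. So consecutive vertices have consecutive images. The degree of $v_0$ then forces the identity. The trails at the even-numbered vertices use all backbone edges. Hence the remaining trails form a solution in $G_0$.

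Let $G'$ be an intertwine of $H_1$ and $H_2$ that is immersed in $G$. Composing immersions gives a red and a blue solution. Since $G_0$ is subcubic, each vertex of degree three in their union is a branch vertex of $G'$. So $G'$ has $2^{\Omega(n^2)}$ vertices.

For simple graphs, subdivide every edge of $G$ and every backbone edge of $H_1$ and $H_2$. An immersion of the subdivided $H_j$ gives one of $H_j$, so the same argument applies. $\square$

We can now state the main result.

**Theorem 6.** *$f(k)=2^{\Theta(k^2)}$ and $w(k)=2^{\Theta(k^2)}$. In particular, if the graphs in $\mathbf{obs}(\mathcal C_1)$ and $\mathbf{obs}(\mathcal C_2)$ have size at most $k$, then $\mathbf{obs}(\mathcal C_1\cup\mathcal C_2)$ can be computed from these sets in time $2^{2^{O(k^2)}}$.*

*Proof.* Theorems 3, 4 and 5 give
$$2^{\Omega(k^2)}\ \le\ f(k)\ \le\ (k^kw(3k))^{O(1)}\ \le\ 2^{O(k^2)}.$$
Since $k^k=2^{o(k^2)}$ and $w$ is monotone, both estimates follow. For the algorithm, list all graphs up to the size bound and test immersions by exhaustive search. $\square$

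## 7 Conclusions and further work

We have determined the size of the immersion obstructions of a union of two classes, and the linkage function, up to constant factors in the exponent. We have not tried to optimize these constants.

For unions of three or more classes, iterating Theorem 6 gives a tower of exponentials. We do not know whether a single exponential suffices. Our method would require, among other things, a polynomial version of Proposition 3 for more than two path systems, a question raised in [5].

The reduction in Theorem 4 may route a trail through a branch vertex, so it does not apply as it stands to strong immersions. It would be interesting to know whether the exponent is also quadratic for that ordering.
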